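\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{coro}[lem]{Corollary}
\newtheorem{propo}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{rema}[lem]{Remark}
\newtheorem{defi}[lem]{Definition}

\newcommand\GL{\mathrm{GL}}
\newcommand\SL{\mathrm{SL}}
\newcommand\F{{\mathbb F}}
\newcommand\Q{{\mathbb Q}}
\newcommand\Z{{\mathbb Z}}
\newcommand\PP{{\mathbb P}}
\newcommand\cT{{\mathcal T}}
\newcommand\cS{{\mathcal S}}
\newcommand\cA{{\mathcal A}}
\newcommand\cG{{\mathcal G}}
\newcommand\cX{{\mathcal X}}
\newcommand\fg{{\mathfrak g}}
\newcommand\fh{{\mathfrak h}}
\newcommand\fm{{\mathfrak m}}
\newcommand\eps\varepsilon
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
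\DeclareMathOperator{\exc}{exc}

\title{Regular models of modular curves in arbitrary level containing the scalars}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every prime $p$, we determine regular models at $p$ of the fine modular curves whose level at $p$ is the unit group of an arbitrary order in $M_2(\Q_p)$. For $p\ge5$ we treat all curves $X_H$, fine or coarse, such that $H$ contains the scalars $1+p\Z_p$. The wild singularities at the supersingular points are resolved by an explicit finite subtree of the Bruhat--Tits tree of $\GL_2$ over the quaternion division algebra. This extends the results of Edixhoven and Parent on Cartan subgroups of prime level.

AMS 2020 Mathematics Subject Classification: 11G18 (primary), 11G20, 14B05, 14G35.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $p$ be a prime and $H$ an open subgroup of $\GL_2(\widehat\Z)$. The modular curve $X_H$ has a natural model at $p$, a quotient of the regular model of Katz and Mazur \cite{KM}. That quotient is usually singular. Edixhoven and Parent \cite{EP} found regular models when $p\ge5$ and $H$ is a Cartan subgroup of $\GL_2(\F_p)$ or its normalizer. Those groups have order prime to $p$, so all singularities are tame. In higher level one meets wild quotient singularities, unless the moduli problem happens to be regular. The latter is the case for $\Gamma_0(p^n)$ and $\Gamma_1(p^n)$; see \cite{Ed} and \cite{CES} for the coarse curves $X_0(N)$ and $X_1(p)$. For $X^+_{\mathrm{ns}}(p^n)$, Love, Studnia and Vonk \cite{LSV} have given a moduli description of the smooth non-cuspidal locus of the minimal regular model.

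Here we drop both the restriction to prime level and the restriction to Cartan subgroups. Let $R$ be an order in $M_2(\Q_p)$ with $R/\rad R=\F_p$, and put $K=1+\rad R$. We attach to $R$ a finite tree $\cS$ of lattices over the quaternion division algebra. For every $p$, including $2$ and $3$, the supersingular singularities of the fine curve of level $K$ are resolved by projective lines arranged along $\cS$. All multiplicities and intersection numbers are explicit (Theorem~\ref{main}), and so is the minimal resolution (Corollary~\ref{minimal}). Tame quotients then give the unit groups of all orders and, for $p\ge5$, {\em every} $H$ containing the scalars $1+p\Z_p$ (Theorem~\ref{coarse}). This class contains all Cartan subgroups and their normalizers, in any level, as well as the exceptional subgroups left aside in \cite{EP}. Every open subgroup of $\SL_2(\widehat\Z)$ is of the form $H\cap\SL_2(\widehat\Z)$ for such an $H$. We do not treat groups without those scalars, nor the coarse curves at $2$ and $3$.

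Unlike \cite{EP}, we use no semistable model. Neither do we compute the wild rings of invariants at the supersingular points. The genus of the curve is known, and the adjunction formula spreads it over the dual graph of any resolution. We bound from below the share of each piece of that graph, using CM points, the lengths of paths, and an inequality of Lorenzini \cite{Lo}. A volume computation in $R/\Z_p$ shows that these lower bounds already add up to the genus. So they are all equalities, and this determines the graph. The idea of approximating the Lubin--Tate tower by the square of a formal group comes from Weinstein's work \cite{We}. Subtrees cut out by integrality conditions occur in a similar way in the work of Kudla and Rapoport \cite{KR}.

\medskip

{\bf Notation.} We put $q=p^2$, $k=\overline\F_p$, $W=W(k)$, $O=W[\zeta_p]$ and $\pi=1-\zeta_p$. The valuation of $\Q_p$ is $\ord$. We fix $M\ge3$ prime to $p$, and write $X(Mp^N)$ for the compactified Katz--Mazur model over $W$. Let $D$ be the quaternion division algebra over $\Q_p$, with maximal order $O_D$, involution $a\mapsto\bar a$, uniformizer $\Pi$ such that $\Pi^2=p$, and valuation $v_D$ such that $v_D(\Pi)=1$. In Sections \ref{structure} and \ref{fine}, $R\subset M_2(\Z_p)$ is an order with $R/\rad R=\F_p$, and
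\[
K=1+\rad R,\qquad p^\Delta=[M_2(\Z_p):R].
\]
The integer $N$ is large. The image $G$ of $K$ in $\GL_2(\Z/p^N\Z)$ has order $p^{4N-1-\Delta}$.

\section{Some structural results on orders and on $X(p^N)$}
\label{structure}

\subsection{The tree of an order}

Let $\cT$ be the tree of right $O_D$-lattices $\Lambda\subset D^2$, taken up to $\Lambda\sim\Lambda\Pi$. The $q+1$ neighbours of $\Lambda$ are the lattices strictly between $\Lambda$ and $\Lambda\Pi$. For $g\in\GL_2(D)$ put $\ell(gO_D^2)=\ord\Nrd(g)$. The ends of $\cT$ are the lines $wD$, that is, the points of $\PP^1(D)=D\cup\{\infty\}$. We identify the vertex $(\tau,1)O_D+(\Pi^\ell,0)O_D$ with the ball $B(\tau,\ell)=\tau+\Pi^\ell O_D$.

Let $o$ be the class of $O_D^2$. We write $|\xi|$ for the distance from $o$ to $\xi$, and $\langle\cdot,\cdot\rangle$ for the length of the common part of the paths from $o$ to two vertices or ends. For $w\ne0$ in $D^2$, let $\ell_w(\xi)=\ell(\Lambda)$, where $\Lambda$ is the lattice of class $\xi$ in which $w$ is primitive. This function increases by $1$ at each step towards $wD$. If $w$ is primitive in $O_D^2$, then $\ell_w(\xi)=2\langle\xi,w\rangle-|\xi|$.

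The {\em rational} ends $\PP^1(\Q_p)$ span a subtree $\cT_0$, whose vertices are the $B(t,\ell)$ with $t\in\Q_p$. Such a vertex is called {\em unramified} if $\ell$ is even and {\em ramified} if $\ell$ is odd. It has $p+1$, respectively $2$, neighbours in $\cT_0$. The {\em foot} of a vertex or of an irrational end is its projection to $\cT_0$. Let $d(\xi)$ be the distance from $\xi$ to its foot, and put
\[
\eps(\xi)=p+1\ \text{ if the foot is unramified},\qquad \eps(\xi)=2\sqrt p\ \text{ if it is ramified}.
\]

We identify $M_2(\Q_p)/\Q_p$ with the space of binary quadratic forms, written as polynomials of degree at most $2$, by $(a_{ij})\mapsto a_{21}t^2+(a_{22}-a_{11})t-a_{12}$. Let $\fg$ be the image of $R$. It has index $p^\Delta$ in the lattice of integral forms. For $w=(w_1,w_2)\in D^2$ put $f_w=\Nrd(w_2t-w_1)$.

\begin{defi}
Let $\cS$ be the set of vertices $\Lambda$ such that
\[
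p^{\lfloor(\Delta-\ell(\Lambda))/2\rfloor}f_w\in\fg\qquad\text{for all }w\in\Lambda .
\]
A vertex of $\cS$ is {\em white} if $\Delta-\ell(\Lambda)$ is odd, and {\em black} otherwise. For any vertex $\xi$ of $\cT$ put
\[
h(\xi)=\Delta-d(\xi)+\mathrm{dist}(\xi,\cS),\qquad
m(\xi)=\begin{cases}\eps(\xi)\,p^{(h(\xi)-3)/2}&\text{if $\xi$ is a white vertex of $\cS$,}\\
\eps(\xi)\,p^{(h(\xi)-2)/2}&\text{otherwise.}\end{cases}
\]
\end{defi}

These definitions are compatible with conjugation of $R$ by $\GL_2(\Q_p)$.

\begin{lem}
\label{tree}
\begin{enumerate}
\item[(a)] The set $\cS$ is a finite subtree. It meets $\cT_0$, and $K$ fixes it pointwise.
\item[(b)] In $\cS$, white vertices have valence $q+1$, and black vertices have valence $1$, $p+1$ or $q+1$. At a vertex of valence less than $q+1$, the edges leaving $\cS$ form at least two $K$-orbits, each of size $1$ or $p$.
\item[(c)] Let $\xi_w$ be the last vertex of $\cS$ on a ray from $\cS$ to the end $wD$. If $p^\alpha f_w$ is primitive in $\fg$, then $2\alpha+\ell_w(\xi_w)=\Delta$.
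\end{enumerate}
\end{lem}

\begin{proof}
The dual of $\fg$ is the lattice $\fg^\vee$ of trace zero matrices $x$ with $\tr(xR)\subset\Z_p$. By the correspondence between quaternion orders and ternary forms \cite[Chapter 22]{Vo}, the quadratic form $p^\Delta\det$ is integral on $\fg^\vee$, and
\begin{equation}
\label{clifford}
R=\Z_p+p^\Delta\fg^\vee\fg^\vee .
\end{equation}
Put $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. The value of $x$ on $f_w$ is $w^*Jxw$, where $*$ is the conjugate transpose. Let $\Lambda=gO_D^2$, $\ell=\ell(\Lambda)$ and $n=\lfloor(\Delta-\ell)/2\rfloor$. The Hermitian matrices $h_x=g^*Jxg$ satisfy
\begin{equation}
\label{herm}
\det h_x=\Nrd(g)\det x,\qquad \adj(h_x)h_y=-\Nrd(g)\,g^{-1}xyg .
\end{equation}
In particular $\ord\det h_x\ge\ell-\Delta$ for $x\in\fg^\vee$. So if the diagonal entries of $h_x$ have $v_D\ge\ell-\Delta$, all its entries do. The following are therefore equivalent:
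\begin{enumerate}
\item[(i)] $\Lambda\in\cS$;
\item[(ii)] $p^nf_w\in\fg$ for the two vectors $w$ of some basis of $\Lambda$;
\item[(iii)] for all $x\in\fg^\vee$, the entries of $h_x$ have $v_D\ge\ell-\Delta$.
\end{enumerate}

By (ii), $\cS$ meets each apartment in an interval, so it is convex. It is finite: every vertex $\xi$ has a representative with $\ell=|\xi|$ containing a primitive $w\in O_D^2$, and $f_w$ is then a primitive integral form, so $|\xi|\le\Delta$ on $\cS$. For $\Lambda=\Pi^\Delta O_D\oplus O_D$, the $x$ satisfying the bound in (iii) form a maximal integral lattice for $p^\Delta\det$. All maximal lattices are isometric \cite[91:2]{OM}, hence conjugate under $\mathrm{PGL}_2(\Q_p)=\mathrm{SO}_3$. So $\cS$ meets $\cT_0$. By (iii), (\ref{clifford}) and (\ref{herm}), $R$ preserves each lattice of $\cS$. This proves (a).

If $\Lambda$ is white, $n$ is unchanged for its neighbours $\Lambda'\subset\Lambda$, which thus lie in $\cS$. Let $\Lambda$ be black. By (ii), the neighbour $wO_D+\Lambda\Pi$ lies in $\cS$ if and only if $p^{n-1}f_w\in\fg$. This proves (c). The same condition says that $w$ is isotropic for all the Hermitian forms $p^nh_x \bmod\Pi$ on $\Lambda/\Lambda\Pi=\F_q^2$. These forms make up an $\F_p$-space $\fh$.

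The image of $R$ in $M_2(\F_q)$ is spanned by $1$ and the $\adj(h)h'$ with $h,h'\in\fh$. Each of these is a scalar plus a nilpotent. Hence the quadratic form $\det$ has discriminant zero on every plane of $\fh$. So every plane contains a non-zero degenerate form, and such a form is orthogonal to all of $\fh$. If $\fh$ contains no non-zero degenerate form, its dimension is $0$ or $1$. There are then $q+1$ or $p+1$ isotropic lines, and $K$ acts trivially on $\F_q^2$. Otherwise we may assume $\mathrm{diag}(1,0)\in\fh$. By orthogonality the second basis vector is isotropic for all of $\fh$, and it spans the only such line. The degenerate forms in $\fh$ are then the multiples of $\mathrm{diag}(1,0)$, so $\dim\fh\le2$. The image of $R$ has dimension at most $2$, and that of $K$ has order at most $p$. This proves (b).
\end{proof}

If $Q$ is a rational end and $p^\alpha f_Q$ is primitive in $\fg$, part (c) gives
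\begin{equation}
\label{hrational}
h(\xi)=2\alpha+\ell_Q(\xi)\qquad\text{for $\xi$ on the ray from $\xi_Q$ to $Q$.}
\end{equation}
If $wD$ is irrational with foot $\xi$, define the {\em level} of the form $cf_w$ to be $2\ord c+\ell_w(\xi)$. The function $h$ takes a constant value $h(w)$ far along the ray to $wD$, and (c) says that
\begin{equation}
\label{level}
cf_w\in\fg\iff \text{the level of $cf_w$ is at least }h(w).
\end{equation}

\subsection{A counting identity}

By a {\em disc} in $\PP^1(\Q_p)$ we mean a set $B=g\Z_p$ with $g\in\GL_2(\Q_p)$. Its vertex is $u_B=go$. Each $K$-orbit $B$ in $\PP^1(\Q_p)$ is a disc, being the image of a coset $Q+(\rad R)Q$ of a lattice which contains $pQ$ but not $Q$. The differences of the eigenvalues of the elements of $R$ stabilizing a given line of $B$ form an ideal $p^{\beta(B)}\Z_p$.

Conjugate so that $B=\Z_p$, fix $t_0\in B$, and write the forms of $\fg$ as $a+b(t-t_0)+c(t-t_0)^2$. Then $a$ ranges over $\Z_p$. When $a=0$, $b$ ranges over $p^{\beta}\Z_p$. So when $a=b=0$, $c$ ranges over $p^{\Delta-\beta}\Z_p$. As $K$ permutes transitively the $p$ edges at $u_B$ that point into $B$, no vertex of $\cS$ lies beyond them. Hence (\ref{hrational}) gives
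\begin{equation}
\label{beta}
\beta(B)=\Delta-h(u_B)/2 .
\end{equation}

Call an unramified vertex of $\cT_0$ {\em separating} if no orbit $B$ has ends in two different directions at that vertex. Equivalently, $K$ fixes the vertex and its $p+1$ edges in $\cT_0$. There are finitely many separating vertices. At any other vertex of $\cT_0$ fixed by $K$, the edges of $\cT_0$ form exactly two $K$-orbits.

\begin{propo}
\label{count}
We have
\[
(p-1)\sum_{\substack{\xi\in\cS\setminus\cT_0\\ \mathrm{white}}}m(\xi)
+(p-1)\sum_{\xi\ \mathrm{separating}}m(\xi)
+(p+1)\sum_Bp^{\beta(B)-1}=2(p+1)p^{\Delta-2}.
\]
\end{propo}

\begin{proof}
Give the lattice of integral forms the volume $C=2(p+1)p^{2\Delta-2}$. The right side is then the volume of $\fg$. Up to a null set, we cut $\fg$ into three parts.

{\em Split forms.} In the above coordinates, the map $(t_0,b,c)\mapsto b(t-t_0)+c(t-t_0)^2$ has Jacobian $\pm b$. Each form has two roots, so the split forms of $\fg$ have volume
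\[
\frac C2\sum_Bp^{\beta(B)-\Delta}\int_{p^{\beta(B)}\Z_p}|b|\,db=\sum_Bp^{\Delta-\beta(B)-1}.
\]

{\em Irreducible forms of level at most $\Delta-2$.} The roots in $D$ of an irreducible form all have the same foot. The forms of foot $o$ and level $0$ are those irreducible modulo $p$. The forms of foot $B(0,1)$ and level $1$ are the unit multiples of Eisenstein polynomials. These two sets have volume $C(p-1)^2/2p^2$ and $C(p-1)^2/p^4$. By scaling and conjugation, the forms of foot $\xi$ and level $c$, of the right parity, have volume
\begin{equation}
\label{vol}
(p-1)\,j_\xi\,\eps(\xi)\,p^{2\Delta-5-3c/2},
\end{equation}
where $j_\xi=q-p$ or $q-1$ is the number of edges leaving $\cT_0$ at $\xi$.

On the set of $\tau\in D$ with a given foot, the characteristic polynomial takes Haar measure to a multiple of Haar measure. Indeed $\tau=y+z\Pi$, with $y,z\in W(\F_q)$, has polynomial $t^2-\mathrm{Tr}(y)t+\mathrm N(y)-p\,\mathrm N(z)$. For the foot $o$ and fixed $z$, this is an \'etale double cover in $y$. For the foot $B(0,1)$, one uses that trace and norm are surjective homomorphisms.

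Now let $c=\Delta-1-d$ with $d\ge1$. By (\ref{level}) and Lemma~\ref{tree}(b), a form of level $c$ with root $\tau$ lies in $\fg$ if and only if the vertex $\xi'$ at distance $d$ from $\cT_0$ on the ray to $\tau$ lies in $\cS$. That vertex is then white. There are $j_\xi q^{d-1}$ vertices at distance $d$ with foot $\xi$, and (\ref{vol}) divided by this number is $(p-1)m(\xi')$. So this part of $\fg$ has the first sum of the proposition as its volume.

{\em Irreducible forms of level at least $\Delta-1$.} Call their volume $V$. It remains to prove that $V$ equals
\[
V'=(p-1)\sum_{\xi\ \mathrm{separating}}m(\xi)+\sum_B\bigl((p+1)p^{\beta(B)-1}-p^{\Delta-\beta(B)-1}\bigr).
\]
Through (\ref{beta}), $V'$ makes sense for any partition of $\PP^1(\Q_p)$ into discs pointing away from $\cS$. It is unchanged when a disc $B$ is cut into its $p$ maximal subdiscs: $\beta$ drops by $1$, and $u_B$ becomes separating, with $m(u_B)=(p+1)p^{\Delta-\beta(B)-1}$. Put $a=\lfloor\Delta/2\rfloor$, and let $u$ be the number of unramified vertices of $\cS\cap\cT_0$. The unramified vertices of $\cT_0\setminus\cS$ nearest to $\cS$ number $b=(p-1)u+2$, and they have $h=2a+2$. Using their discs we get
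\[
V'=(p^2-1)p^{a-1}u+b\bigl((p+1)p^{\Delta-a-2}-p^a\bigr).
\]

On the other hand, put $c_\xi=\Delta-1$ if $\xi$ is a white vertex of $\cS$, and $c_\xi=h(\xi)$ otherwise. By (\ref{level}), $V$ is the sum of (\ref{vol}) over $\xi\in\cT_0$ and $c\ge c_\xi$, so
\[
(p^2+p+1)\,p^{3a+3-2\Delta}\,V=\sum_{\xi\in\cT_0}j_\xi\,\eps(\xi)\,p^{1+3a-3c_\xi/2}.
\]
Each of the $b$ subtrees spanned by our discs contributes $p+2$, by summing two geometric series. Each of the $u$ unramified vertices of $\cS$ contributes $p^2(p^2-1)$. Each of the $b$ ramified vertices leading to the discs contributes $2(p^2-1)$. Each of the other $u-1$ ramified vertices contributes $2(p^2-1)$ if $\Delta$ is odd, and $2p^3(p^2-1)$ if $\Delta$ is even. (If $u=0$, then $\Delta$ is odd, and the total $b+u-1=1$ is still correct.) Adding up,
\[
V=\begin{cases}p^{a-1}\bigl((p-1)(p+2)u+2\bigr)&\text{if }\Delta=2a+1,\\
p^{a-2}\bigl((p-1)(2p+1)u-2(p^2-p-1)\bigr)&\text{if }\Delta=2a.\end{cases}
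\]
In both cases $V=V'$.
\end{proof}

\subsection{Valuations and CM points in a supersingular residue class}
\label{valuations}

Let $G_0$ be the formal group of height $2$ over $k$. We choose a coordinate $T$ in which $\Pi\in O_D=\mathrm{End}(G_0)$ is $T^p$ and $\mu_{q-1}$ acts linearly. The completed local ring $(\cA,\fm)$ of $X(Mp^N)$ at a supersingular point is the deformation ring of $G_0$ with Drinfeld level $p^N$ structure. It carries an action of $\GL_2(\Z_p)\times O_D^\times$. For $P\in\Z_p^2$, let $\phi(P)\in\fm$ be the coordinate of the corresponding torsion point. By \cite[Chapters 5 and 13]{KM}, $\cA$ is regular with parameters $x=\phi(1,0)$ and $y=\phi(0,1)$. The Igusa branches are the curves $\phi(P)=0$ with $P$ primitive, and $p$ is a unit times the product of the $\phi(P)$ over all primitive $P$ modulo $p^N$.

The maximal ideal of the deformation ring in each level lies in the square of that in the next level. So the universal formal group is $G_0$ modulo $\fm^{2^N}$. For $w\in O_D^2$ let
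\[
[w]\in\cA\quad\text{be a lift of}\quad \bar w_1(x)+_{G_0}\bar w_2(y)\bmod\fm^{2^N}.
\]
We take $[P]=\phi(P)$ for $P\in\Z_p^2$. Modulo $\fm^{2^N}$, the map $w\mapsto[w]$ is additive for $+_{G_0}$ and satisfies $[wa]=\bar a([w])$. It is equivariant when $\GL_2(\Z_p)\times O_D^\times$ acts on $O_D^2$ by left multiplication.

Fix a radius $\rho$ such that the ball of radius $\rho-2$ about $o$ contains $\cS$ and all separating vertices, and take $N$ large with respect to $\rho$. Let $(w',w)$ be a basis of $O_D^2$, so that $[w'],[w]$ are parameters of $\cA$. For $1\le s\le p^\rho$ consider the monomial valuation $\nu$ with $\nu[w']=1$ and $\nu[w]=s$. For any primitive $w''=wa+w'b$ we have
\[
\nu[w'']=\min(s,p^{v_D(b)})=\min(s,p^{\langle w,w''\rangle}).
\]
So $\nu$ depends only on the point at distance $\log_ps$ from $o$ on the ray to $wD$, and it determines that point. This embeds the ball of radius $\rho$ in $\cT$ equivariantly in the space of valuations of $\cA$. A vertex $\xi$ gives a divisorial valuation $\ord_\xi$. Its residue curve is a projective line with coordinate $[w]/[w']^{p^{|\xi|}}$, and the edges at $\xi$ correspond to the $\F_q$-points of that line. We have
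\begin{equation}
\label{upstairs}
\ord_\xi\phi(P)=p^{\langle\xi,P\rangle}\quad(P\text{ primitive}),\qquad
\ord_\xi\pi=\eps(\xi)\,p^{2N-2+(|\xi|-d(\xi))/2}.
\end{equation}
For the second formula, sum the first over the $(p^2-1)p^{2N-2}$ primitive $P$ and divide by $p-1$. The mean of $p^{\langle\xi,P\rangle}$ is $p^j$ if the foot of $\xi$ is at distance $2j$ from $o$, and $2p^{j+1}/(p+1)$ if it is at distance $2j+1$.

Since $\det K\subset1+p\Z_p$, the ring $\cA^K$ is an $O$-algebra.

\begin{lem}
\label{CM}
Let $e$ be an edge which leaves $\cS$ at $\xi$ and is not in $\cT_0$. For $N$ large, the generic fibre of $\mathrm{Spec}\,\cA$ has a closed point lying in the direction $e$ from $\xi$, whose image in $\mathrm{Spec}\,\cA^K$ has degree at most $m(\xi)$ over $O[1/p]$.
\end{lem}

\begin{proof}
Choose an end $wD$ beyond $e$, with $w$ primitive. It is irrational, and $h(w)=h(\xi)$. It is stable under the quadratic field $L\subset M_2(\Q_p)$ whose image in the space of forms is $\Q_pf_w$. Fix $P\ne0$ in $\Z_p^2$. The $L$-stable lines in $D^2=LP\otimes D$ correspond bijectively to the embeddings $\iota\colon L\to D$: the line of $\iota$ is spanned by $aP-P\,\overline{\iota(a)}$, for any $a\in L\setminus\Q_p$.

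We use the quasi-canonical liftings of \cite{Gr}. Let $\breve L$ be the completed maximal unramified extension of $L$. Identify $\Q_p^2$, as an $L$-space, with the rational Tate module of the Lubin--Tate group of $L$ over $\breve L$. Let $G'$ be the isogenous group with Tate module $\Z_p^2$, and identify its special fibre with $G_0$. This gives a point $z_N$ of $\mathrm{Spec}\,\cA$ in each level $N$, and an embedding $\iota$ by reduction of endomorphisms. Changing the identifications conjugates $\iota$ by $O_D^\times$ or composes it with the involution of $L$. The normalizer of $\iota(L)$ in $D^\times$ contains an element of odd valuation, so by Skolem--Noether every $\iota$ occurs. Take the one that corresponds to $wD$.

For $a\in L\cap M_2(\Z_p)$ we have $\phi(aP)\equiv\iota(a)(\phi(P))$ at $z_N$, modulo the maximal ideal of a fixed finite extension of $W$. The valuations of $x$ and $y$ at $z_N$ tend to $0$. So for large $N$ the valuation of $[w]$ at $z_N$ exceeds $p^\rho$ times that of $\fm$, and $z_N$ lies in the direction $e$.

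The Galois group of $\breve L$ acts on the Tate module through $O_L^\times$. Hence the image of $z_N$ has degree at most $[\breve L:W[1/p]]\,[O_L^\times:K\cap L]/(p-1)$ over $O[1/p]$. By (\ref{level}), $R\cap L=\Z_p+p^jO_L$, where $h(w)=2j$ if $L$ is unramified and $h(w)=2j+1$ if it is ramified. The bound is $(p+1)p^{j-1}$ or $2p^j$ respectively, which is $m(\xi)$.
\end{proof}

\section{Regular models for the level structures $1+\rad R$}
\label{fine}

\subsection{Regular model for $X_K$}

\begin{theo}
\label{main}
Let $p$ be any prime, and let $X_K=X(Mp^N)/K$, a normal curve over $O$. It has a resolution $\cX_K$, which is an isomorphism outside the supersingular points, and whose special fibre $\mathrm{div}(\pi)$ is as follows.
\begin{enumerate}
\item[(a)] For each $K$-orbit $B$ in $\PP^1(\Q_p)$ there is an Igusa part $I_B$. It is a copy of the smooth Igusa curve of level $p$ over $X(M)_k$, with multiplicity $p^{\beta(B)-1}$.
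\item[(b)] Above each supersingular point lies a tree of projective lines crossing transversally. It has a line $E_\xi$ of multiplicity $m(\xi)$ for each vertex $\xi$ of $\cS$. If $\xi$ and $\xi'$ are adjacent, $E_\xi$ and $E_{\xi'}$ are joined by a chain of $p-2$ lines of self-intersection $-2$, along which the multiplicities are in arithmetic progression.
\item[(c)] The part $I_B$ meets each tree once, transversally. It does so at the point of $E_\xi$ given by the $K$-orbit of edges through which the rays to $B$ leave $\cS$. Two parts $I_B$ and $I_{B'}$ through the same point have intersection number $p^{i+1}-p$ there, where $i$ is the distance from $\cS$ to the vertex at which the rays to $B$ and $B'$ separate.
\item[(d)] If $\xi$ is white, then $E_\xi^2=-(p^2+2)$. If $\xi$ is black, of valence $1$, $p+1$ or $q+1$, then $E_\xi^2=-1$, $-p$ or $-(p^2-p+1)$ respectively.
\end{enumerate}
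\end{theo}

\begin{rema}
Normal crossings fail only where several Igusa parts meet. Blowing up until those parts are separated gives a model with normal crossings. As in \cite{EP}, we say ``part'' because $X(M)_k$ need not be connected.
\end{rema}

The proof needs one numerical lemma. Put $\lambda=(q-1)/(q+1)$ and $\theta=1-1/p$. One checks that
\begin{equation}
\label{constants}
\lambda>\theta,\qquad \theta(p+2)>\lambda(p+1),\qquad 3\theta>2\lambda .
\end{equation}

\begin{lem}
\label{edge}
Let $n_i=(a_i,b_i)$, for $0\le i\le l$, be vectors with positive coordinates in $\Z[1/p]$. Assume that $n_0\in p^\Z(1,1)$, that $n_l\in p^\Z(p,1)$, and that each $a_{i+1}b_i-a_ib_{i+1}$ is a positive integer. Then, in each coordinate,
\[
\lambda(n_0+n_l)+\theta\sum_{0<i<l}n_i\ \ge\ \lambda\,(p+1,\,2).
\]
If equality holds in one coordinate, then $l=1$, and $(n_0,n_1)$ is $((1,1),(p,1))$ or $((p,p),(1,1/p))$.
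\end{lem}

\begin{proof}
If $l=1$, then $n_0=p^s(1,1)$ and $n_1=p^{s'}(p,1)$ with $s+s'\ge0$, and the claim is clear. Let $l\ge2$. By (\ref{constants}) it suffices to show that $\sum a_i\ge p+2$ and $\sum b_i\ge3$.

For $i<j$, the difference $b_i/a_i-b_j/a_j$ is an integral combination of the $1/a_ca_{c+1}$ with $i\le c<j$. If it has negative valuation, one of the products $a_ca_{c+1}$ is divisible by $p$. This applies to $(i,j)=(0,l)$. Suppose $\sum a_i<p+2$. Then there is only one such consecutive pair, and it is $\{p,1\}$. One of its members has an index $i\ne0,l$, and $b_i/a_i\in\Z[1/p]$. The differences for $(0,i)$ and $(i,l)$ lie in $\Z[1/p]\cap(0,1)$, so both have negative valuation. This gives two distinct pairs, a contradiction.

Argue likewise with $a_j/b_j-a_i/b_i$, which is the unit $p-1$ for $(0,l)$. Some $b_cb_{c+1}$ is an integer. If $\sum b_i<3$, there is only one such pair, and it is $\{1,1\}$ or, for $p=2$, possibly $\{2,1/2\}$. A member of index $i\ne0,l$ yields two differences in $\Z[1/p]\cap(0,p)$. Both have valuation at most $0$, which again gives two distinct pairs.
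\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
{\em Step 1: ordinary points and cusps.} Let $Q\in\Z_p^2$ be primitive, in the orbit $B$. Put $\beta=\beta(B)$, and let $p^\alpha f_Q$ be primitive in $\fg$. At an ordinary point of the Igusa part $I'_Q$ of $X(Mp^N)$, the completed local ring is $W[\zeta_{p^N}][[t^{1/p^N}-1]]$, where $t$ is a Serre--Tate parameter. In a basis starting with $Q$, the inertia group consists of the matrices $\left(\begin{smallmatrix}a&b\\0&1\end{smallmatrix}\right)$. They act by $\zeta_{p^N}\mapsto\zeta_{p^N}^a$ and $t^{1/p^N}\mapsto\zeta_{p^N}^bt^{1/p^N}$ (see \cite[Chapters 8, 10 and 13]{KM}).

Those in $K$ have $(a,b)=(1+p^\beta i,\,b_0i+p^\alpha j)$ with $i,j\in\Z_p$, for a fixed $b_0$. They fix $z=\zeta_{p^{\alpha+\beta}}^{-b_0}t^{1/p^\alpha}$. Comparing degrees, the ring of invariants is $W[\zeta_{p^\beta}][[z-1]]$. At a cusp the same argument, with $t$ the $M$-th root of the Tate parameter, gives $W[\zeta_{p^\beta}][[z]]$.

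So away from the supersingular points $X_K$ is regular, and $I_B$ is smooth of multiplicity $p^{\beta-1}$ and transversal to the cusps. The stabilizer of $I'_Q$ in $K$ acts on it through the diamond operators $1+p\Z_p$. So the normalization of $I_B$ is a Frobenius twist of the Igusa curve of level $p$, which is defined over $\F_p$. The map $I'_Q\to I_B$ has degree $p^{N-1}\cdot p^{N-\alpha}$, and it is totally ramified at the supersingular points.

\medskip

{\em Step 2: the dual graph.} Call {\em marked} the divisorial valuations of $\cA^K$ induced by the vertices of $\cS$ and by the separating vertices. Choose a resolution of $\cA^K$ on which they all appear and $\mathrm{div}(\pi)$ has strict normal crossings, and which is minimal with these properties. The punctured spectrum of $\cA$ is simply connected, so that of $\cA^K$ has a $p$-group as fundamental group. The exceptional divisor is therefore a tree of rational curves. Let $\cG$ be its dual graph, with one extra {\em Igusa end} for each $I_B$. Write $r_v$ and $\val v$ for the multiplicity and valence of a vertex. Unmarked exceptional curves of valence at most $2$ have self-intersection at most $-2$.

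Use this resolution at each of the $s$ supersingular points of $X(M)_k$. By adjunction, the degree of $\Omega^1(\mathrm{cusps})$ on the generic fibre is the sum over all components of $r_v(2g_v-2+\val v)$, where cusps are counted in the valence. On $X(M)$ this degree is $2s/(p-1)$, by the Kodaira--Spencer isomorphism and the simplicity of the zeros of the Hasse invariant. Over $O[1/p]$, the cover $X_K\to X(M)$ has degree $(p^2-1)p^{\Delta-2}$ and is \'etale outside the cusps. The Igusa curve of level $p$ is a tame cover of $X(M)_k$ of degree $p-1$, branched only at the supersingular points. So $I_B$ contributes $p^{\beta(B)-1}(p+1)s$. Dividing by $s$ and comparing with Proposition~\ref{count}, we get
\begin{equation}
\label{budget}
\sum_{v\ \mathrm{exceptional}}r_v(\val v-2)
=(p-1)\sum_{\substack{\xi\in\cS\setminus\cT_0\\ \mathrm{white}}}m(\xi)+(p-1)\sum_{\xi\ \mathrm{separating}}m(\xi).
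\end{equation}

A {\em dead branch} at $v$ is a connected component $Y$ of $\cG\setminus\{v\}$ with no marked vertex and no Igusa end. Its {\em weight} is $r_v+\sum_{u\in Y}r_u(\val u-2)$. If $Y$ is a chain, its weight is $r_v-r$, where $r$ is the multiplicity of its last curve. That number divides all multiplicities of $Y$, and by minimality it is a proper divisor of $r_v$. If $Y$ is not a chain, its weight is at least $r_v$. Indeed, let $u$ be its first fork. The weight is $r_v-r_u$ plus the weights of at least two dead branches at $u$, and by induction each of these is at least $r_u/2$. In particular all weights are positive.

\medskip

{\em Step 3: lengths.} We use the following facts from \cite[Section 2]{BN}. The dual graph of a normal crossings model embeds in the Berkovich space of the generic fibre, as a set of monomial valuations. The space retracts onto it, and an arc with both ends on the graph stays in the graph. Giving the edge between $v$ and $v'$ the length $1/r_vr_{v'}$ defines a metric which is compatible with blow-ups. The space of $X_K$ is the quotient by $G$ of that of $X(Mp^N)$. So a path in $\cT$ between marked vertices, being fixed by $K$, maps injectively onto a path in $\cG$. At a marked vertex, distinct $K$-orbits of edges of $\cT$ give distinct points of the corresponding curve.

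Let $e$ be an edge of such a path, with ends $\xi$ and $\xi'$, where $|\xi'|=|\xi|+1$. Upstairs it is the cone spanned by $(1,p^{|\xi|})$ and $(1,p^{|\xi'|})$, and its length is $(p-1)p^{|\xi|}/(\ord_\xi\pi\cdot\ord_{\xi'}\pi)$. A valuation of rational rank two on $e$ is fixed by $G$ and has residue field $k$. Such Abhyankar valuations have no defect in finite extensions \cite[Theorem 1.1]{Ku}. So the value group downstairs has index $|G|$ in the one upstairs. Hence the map on cones of monomial valuations is piecewise linear with determinant $\pm|G|$, and it multiplies lengths by $|G|$. By (\ref{upstairs}), the image of $e$ has length
\[
\frac{(p-1)\,p^{(5+d(\xi)+d(\xi'))/2-\Delta}}{\eps(\xi)\eps(\xi')}.
\]
In terms of $m$, this is
\begin{equation}
\label{length}
\frac{(p-1)\,p^{i}}{m(\xi)\,m(\xi')},
\end{equation}
where $i$ is the larger of the distances from $\xi$ and $\xi'$ to $\cS$.

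\medskip

{\em Step 4: the edges of $\cS$.} Put $\delta_\xi=r_\xi-m(\xi)$ for $\xi\in\cS$. Let $e$ be an edge of $\cS$, with white end $\xi$ and black end $\xi'$. Let $\omega_e$ be the total weight of the dead branches at the interior vertices of its image. We claim that
\begin{equation}
\label{edgeineq}
\omega_e+\lambda(\delta_\xi+\delta_{\xi'})\ge0 .
\end{equation}

Identify the cone of $e$ with the one spanned by $(1,1)$ and $(p,1)$, in such a way that the linear form $\nu\mapsto\nu(\pi)$ takes the values $m(\xi)$ and $m(\xi')$ at these vectors. This form has non-negative coefficients, because $m(\xi)\le m(\xi')\le p\,m(\xi)$. By (\ref{upstairs}), the new coordinates are $\nu[w]$ and $\nu[w']$, in some order, multiplied by powers of $p$.

Let $u_0=\xi,u_1,\dots,u_l=\xi'$ be the ends of the image of $e$ and the forks of $\cG$ on it. Let $n_i$ be the vector on the ray of $u_i$ at which $\pi$ has the value $r_{u_i}$. Ramification indices are powers of $p$. So $n_i\in\Z[1/p]^2$, $n_0\in p^\Z(1,1)$ and $n_l\in p^\Z(p,1)$. By Step 3, the part between $u_i$ and $u_{i+1}$ has length $|\det(n_i,n_{i+1})|/r_{u_i}r_{u_{i+1}}$. That part is a chain. For a chain, the length times the two end multiplicities is a positive integer, namely the determinant of the negative of the intersection matrix of its interior curves. So Lemma~\ref{edge} applies.

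Each interior $u_i$ carries a dead branch, of weight at least $\theta r_{u_i}$. This needs proof only for a chain, with last multiplicity $r$ say. A valuation of $\cA$ above its last curve retracts to the point $u_i$ of $e$. It is therefore centred at a point of the toric divisor of $u_i$ through which no other component of $\mathrm{div}(\pi)$ passes, and its multiplicity is a multiple of that of the toric divisor. So the integer $r_{u_i}/r>1$ is a power of $p$, as required.

Applying the form $\nu(\pi)$ to Lemma~\ref{edge} now gives (\ref{edgeineq}). In case of equality the image of $e$ has no interior fork, and $\delta_\xi=0$ if and only if $\delta_{\xi'}=0$.

\medskip

{\em Step 5: the rational directions.} Consider a $K$-orbit of edges of $\cT_0$ leaving $\cS$ at $\xi$. Let $Z$ be the set of exceptional vertices of $\cG$ in that direction from $\xi$, and put
\[
\exc(Z)=\sum_{v\in Z}r_v(\val v-2)-(p-1)\sum_{\eta\in Z\ \mathrm{separating}}m(\eta).
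\]
We claim that
\begin{equation}
\label{ratineq}
\exc(Z)\ge\max(0,-\delta_\xi).
\end{equation}

Choose a primitive $P\in\Z_p^2$ in another $K$-orbit of directions at $\xi$, and put $F=\prod_{g\in G}\phi(gP)\in\cA^K$. Let $Q$ be a primitive vector in the direction of $Z$, with orbit $B$, and let $F\cdot I_B$ be the order of $F$ on the normalized branch $I_B$. Let $\eta$ be $\xi$ or a separating vertex between $\xi$ and $Q$. Then $\eta$ lies on the geodesic from each $gP$ to $Q$, so
\[
\langle\eta,gP\rangle=\langle gP,Q\rangle+(|\eta|-\ell_Q(\eta))/2 .
\]
The order of $\phi(gP)$ on $I'_Q$ is $p^{\langle gP,Q\rangle}$. By Step 1, the sum of these orders is $p^{2N-1-\alpha}(F\cdot I_B)$. So (\ref{upstairs}) and (\ref{hrational}) give
\[
\frac{\ord_\eta F}{\ord_\eta\pi}=\frac{(F\cdot I_B)\,p^{1-\alpha-\ell_Q(\eta)/2}}{\eps(\eta)}=\frac{F\cdot I_B}{m(\eta)} .
\]
Taking $\eta=\xi$ shows that $F\cdot I_B$ is the same for all $B$ in the direction of $Z$.

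For $v\in Z\cup\{\xi\}$, let $x(v)>0$ be the order of $F$ along the curve $v$, divided by $F\cdot I_B$. Put $\mu(v)=r_v/x(v)$. Then $\mu=m$ at $\xi$ and at the separating vertices. We put $x=0$ at the Igusa ends in this direction, along which $F$ does not vanish. At their neighbours $x=1$. If $Z$ is empty we get $\delta_\xi=0$, so assume that it is not.

At each $v\in Z$, the sum of the values of $x$ at the neighbours is $-E_v^2\,x(v)$, and the same holds for $r$. Let $v^-$ be the neighbour of $v$ towards $\xi$, and let $Z_v\subset Z$ consist of $v$ and the vertices beyond it. The two relations show that $x(v^-)r_v-x(v)r_{v^-}$ is the total multiplicity of the Igusa ends attached to $Z_v$. So $\mu(v)\ge\mu(v^-)$, with equality if there are no such ends.

Suppose that $Z_v$ has $n\ge1$ Igusa ends. Let $\kappa$ be the least common denominator of $x$ on $Z_v\cup\{v^-\}$. We use Lorenzini's inequality \cite[4.7]{Lo}: if a finite tree carries positive integers $y_u$ with greatest common divisor $1$, each dividing the sum of its neighbours, then $\sum y_u(\val u-2)\ge-2$. Take $y=\kappa x$ on $Z_v\cup\{v^-\}$, without the Igusa ends. Continue beyond $v^-$ by the chain given by the Euclidean algorithm, which ends with $g=\gcd(y_v,y_{v^-})$. We obtain $\kappa\sum_{Z_v}x(u)(\val u-2)-n\kappa-g\ge-2$, with valences taken in $\cG$. Hence
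\begin{equation}
\label{lor}
\sum_{u\in Z_v}x(u)(\val u-2)\ \ge\ n-1/\kappa .
\end{equation}

Let $c_u$ be the number of edges at $u$ that point away from $\xi$ and lead to an Igusa end. Put $z(u)=x(u)(\val u-2)-\max(c_u-1,0)$. Then (\ref{lor}) says that $\sum_{Z_v}z\ge1-1/\kappa\ge0$. Separating vertices have $c_u\ge p$. Summation by parts gives
\[
\exc(Z)\ \ge\ \sum_{u\in Z}\mu(u)z(u)
=m(\xi)\sum_Zz+\sum_{v\in Z}\bigl(\mu(v)-\mu(v^-)\bigr)\sum_{Z_v}z\ \ge\ m(\xi)(1-1/\kappa_0),
\]
where $\kappa_0$ is the least common denominator of $x$ on $Z\cup\{\xi\}$. Since $r_\xi/m(\xi)=x(\xi)\ge1/\kappa_0$, this proves (\ref{ratineq}). It also shows that $x$ is integral if $\exc(Z)=0$.

\medskip

{\em Step 6: all inequalities are equalities.} For $\xi\in\cS$, let $\sigma$ be its valence in $\cS$. Let $n$ be the number of $K$-orbits of edges of $\cT_0$ leaving $\cS$ at $\xi$, and $n'$ the number of other orbits of edges leaving $\cS$ there. Let $\omega_\xi$ be the total weight of the dead branches at $\xi$.

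Along an edge of $\cS$ pointing away from $\cT_0$, $m$ is divided by $p$ if the outer end is white, and is unchanged otherwise. At a vertex of $\cS\cap\cT_0$, the edges of $\cT_0$ form $p+1$ orbits if it is separating, and $2$ otherwise. Therefore
\[
\sum_{\xi\in\cS}m(\xi)(\sigma+n-2)
=(p-1)\sum_{\substack{\xi\in\cS\setminus\cT_0\\ \mathrm{white}}}m(\xi)+(p-1)\sum_{\substack{\xi\in\cS\\ \mathrm{separating}}}m(\xi).
\]
Subtracting this from (\ref{budget}), we find
\begin{equation}
\label{zero}
\sum_{e}\bigl(\omega_e+\lambda(\delta_\xi+\delta_{\xi'})\bigr)+\sum_{\xi\in\cS}T_\xi=0,\qquad
T_\xi=(\sigma+n-2-\lambda\sigma)\delta_\xi+\omega_\xi+\sum_{Z\text{ at }\xi}\exc(Z).
\end{equation}

If $\sigma=q+1$, then $n=0$ and $\sigma-2=\lambda\sigma$, so $T_\xi=\omega_\xi\ge0$. Suppose $\sigma<q+1$. If $\delta_\xi=0$, then $T_\xi\ge0$. If $\delta_\xi<0$, then (\ref{ratineq}) gives $T_\xi\ge(\sigma-2-\lambda\sigma)\delta_\xi>0$.

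Finally let $\delta_\xi>0$. By Lemma~\ref{CM}, each of the $n'$ directions contains a closed point of degree at most $m(\xi)<r_\xi$. The degree of a closed point is a positive integral combination of the multiplicities of the components it meets. So each of these directions carries a dead branch. If that branch is a chain, its last multiplicity is at most $m(\xi)$. In any case its weight is at least $\delta_\xi$. Since $n+n'\ge2$ by Lemma~\ref{tree}(b), we get $T_\xi\ge(1-\lambda)\sigma\delta_\xi>0$.

Thus all terms of (\ref{zero}) are non-negative, and so they all vanish. In particular $\delta_\xi=0$ at a leaf of $\cS$. By the case of equality in Step 4, $\delta_\xi=0$ on all of $\cS$. It follows that all $\omega_e$, $\omega_\xi$ and $\exc(Z)$ are zero.

\medskip

{\em Step 7: conclusion.} The image of an edge of $\cS$ is now a chain. Its curves correspond to vectors in a lattice which, by Step 3, contains the upstairs lattice with $p$-power index. In the coordinates of Step 4 this lattice has covolume $1$ and contains $(1,1)$ and $(p,1)$. So it is $\Z^2$. By minimality the chain is the Hirzebruch--Jung chain of the cone, with vectors $(j,1)$ for $1\le j\le p$.

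Next consider a set $Z$. As $x$ is integral, $r_v\ge\mu(v)$ on $Z$. So $\exc(Z)=0$ forces $Z$ to have no dead branch and no fork other than the separating vertices, where $x=1$. Also $x(\xi)=1$. Along the chains of $Z$ the function $x$ is convex, by minimality, with positive integer values. So $x=1$ on $Z$, the chains consist of $(-2)$-curves, and the Igusa ends are attached directly to marked vertices. Thus $-E_v^2$ is the number of exceptional neighbours of $v$, for each $v\in Z$. We can therefore contract $Z$ to a regular point, starting from its extremities. Doing so for all $Z$ defines $\cX_K$.

Near such a point $\mathrm{div}(F)=(F\cdot I_B)E_\xi$. So $I_B\cdot E_\xi=1$, and $I_B$ is smooth and transversal to $E_\xi$. The intersection number of $I_B$ and $I_{B'}$ is the number of steps in $\cG$ from $\xi$ to the vertex where they separate. A chain of $(-2)$-curves with $c$ steps and end multiplicities $r,r'$ has length $c/rr'$. By (\ref{length}), the number of steps is $\sum_{j=1}^i(p-1)p^j=p^{i+1}-p$. This proves (a), (b) and (c).

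Part (d) follows from $E_\xi\cdot\mathrm{div}(\pi)=0$. Write $m=m(\xi)$. An edge of $\cS$ towards a vertex of multiplicity $m'$ contributes $m+(m'-m)/(p-1)$. At a white vertex the $m'$ add up to $p(p+1)m$, which gives $E_\xi^2=-(q+2)$. At a black vertex, define $m'=\eps(\xi')p^{(\Delta-d(\xi')-3)/2}$ for all $q+1$ neighbours $\xi'$. These add up to $(p+1)m$. By (\ref{beta}), the Igusa parts contribute $p^{\Delta-\lfloor\Delta/2\rfloor-2}$ per edge of $\cT_0$ leaving $\cS$. The other edges leaving $\cS$ contribute $0$. In both cases this is $(m'-m/p)/(p-1)$. Hence $-E_\xi^2=p^2-p+1-\theta(q+1-\sigma)$, as claimed.
\end{proof}

\subsection{The minimal regular model}

\begin{coro}
\label{minimal}
The curve $X_K$ is regular if and only if $\cS$ has exactly one white vertex. Otherwise its minimal resolution is obtained from $\cX_K$ by contracting the leaves of $\cS$ together with their chains. A white vertex with $\sigma$ remaining neighbours then has self-intersection $-1-\sigma$. If the Igusa curves have positive genus, for instance if $M\ge7$, the minimal resolution is the minimal regular model.
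\end{coro}

\begin{proof}
The leaves are black, with self-intersection $-1$. Contracting a leaf and then its chain raises the self-intersection of the adjacent white curve by $1$. This gives $-(q+2)+(q+1-\sigma)=-1-\sigma$. If there is only one white vertex, then $\sigma=0$, and its curve contracts too. Otherwise $\sigma\ge1$ everywhere, and no exceptional curve of self-intersection $-1$ remains.
\end{proof}

\section{Regular models for level structures containing the scalars}

\subsection{The general and the coarse case: $X_H$}

The next lemma is in the spirit of Pink's classification \cite{Pi}.

\begin{lem}
\label{pink}
Let $p\ge5$. Every open pro-$p$ subgroup $K$ of $\GL_2(\Z_p)$ containing $1+p\Z_p$ is $1+\rad R$ for an order $R$ with $R/\rad R=\F_p$.
\end{lem}

\begin{proof}
We may assume that $K$ is upper unipotent modulo $p$. Let $S$ be the set of trace zero $A$ with $1+A\in K$, so that $K=(1+p\Z_p)(1+S)$. For $A,B\in S$, the scalars $A^2$ and $AB+BA$ lie in $p\Z_p$. As $p\ge5$, the power $(1+A)^p$ is a scalar multiple of $1+pcA$ for a unit $c$.

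Let $R'$ be the ring spanned by $1,A,B,AB$. The commutator of $1+A$ and $1+B$ is a scalar multiple of $1+C$, with $C\in S$ and $C\equiv2AB \bmod pR'$. So $1+p$ and the $p$-th powers of $1+A$, $1+B$ and $1+C$ generate $1+pR'$ modulo $p^2R'$. Hence they generate it topologically. Modulo $pR'$, the elements $1+A$ and $1+B$ generate all of $1+\F_pA+\F_pB+\F_pAB$. So $K$ contains $1+p\Z_p+\Z_pA+\Z_pB+\Z_pAB$. It follows that $R=\Z_p+S$ is an order and that $K=1+p\Z_p+S$.
\end{proof}

Let $H\subset\GL_2(\widehat\Z)$ be open, and put $H_p=H\cap\GL_2(\Z_p)$. Let $\Gamma(M)$ be the principal congruence subgroup of level $M$ in $\prod_{l\ne p}\GL_2(\Z_l)$, and choose $M$ so that $H$ contains it. We assume one of the following:
\begin{itemize}
\item $p\ge5$, the group $H_p$ contains the scalars $1+p\Z_p$, and it does not contain $\SL_2(\Z_p)$;
\item $p$ is arbitrary, and $H=R_0^\times\times\Gamma(M)$ for an order $R_0\subsetneq M_2(\Z_p)$.
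\end{itemize}
For the excluded groups see Remark~\ref{good}. An oriented edge $\Lambda\supset\Lambda'\supset\Lambda\Pi$ of $\cT$ gives two characters of its stabilizer in $\GL_2(\Z_p)\times O_D^\times$: the character $\chi$ on $\Lambda'/\Lambda\Pi$ and the character $\chi'$ on $\Lambda/\Lambda'$.

\begin{theo}
\label{coarse}
The group $H_p$ has a normal pro-$p$ Sylow subgroup $K=1+\rad R$, and $\Gamma=H/(K\times\Gamma(M))$ acts on $\cX_K$. The stabilizer of each closed point of the special fibre is abelian of order prime to $p$. Up to raising both to the same power of $p$, its two characters on the cotangent plane are as follows.
\begin{enumerate}
\item[(a)] At an ordinary point or cusp of $I_B$ they are $\det\bmod p$ and $\psi^{1/p^\alpha}$. Here $\psi$ is the character on the cotangent line of $X(M)_k$, and $p^\alpha f_Q$ is primitive in $\fg$ for a primitive vector $Q$ in $B$.
\item[(b)] At the $j$-th double point along an edge of $\cS$, oriented from its white end, they are $\chi'^{\,j+1}/\chi$ and $\chi/\chi'^{\,j}$, for $1\le j\le p-1$.
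\item[(c)] At the point of $E_\xi$ given by an edge leaving $\cS$, whose $K$-orbit has $n$ elements, they are $\chi'$ and $(\chi/\chi')^{p/n}$.
\end{enumerate}
At all other points the stabilizer acts by pseudo-reflections. Consequently $\cX_K/\Gamma$ is a model of the coarse curve $X_H$ over $W$ with only tame cyclic quotient singularities, of the types given by these characters. Their Hirzebruch--Jung resolution is a regular model of $X_H$.
\end{theo}

\begin{proof}
In the first case, the image of $H_p$ modulo $p$ does not contain $\SL_2(\F_p)$, by \cite[IV.3.4, Lemma 3]{Se68} applied to the closed commutator subgroup. So it has order prime to $p$ or lies in a Borel subgroup \cite[Proposition 15]{Se72}. Hence the Sylow subgroup is normal, and Lemma~\ref{pink} applies. The stabilizers in $\GL_2(\Z/M\Z)$ of points of $X(M)_k$ have order dividing $12M$, so the stabilizers in $\Gamma$ have order prime to $p$. In the second case take $R=\Z_p+\rad R_0$. Then $\Gamma$ is $\F_p^\times$, $\F_p^\times\times\F_p^\times$ or $\F_q^\times$.

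On the supersingular local rings, $H$ acts through pairs $(g,\gamma)\in\GL_2(\Z_p)\times O_D^\times$ with $g$ normalizing $K$. These pairs preserve $\cS$, so $\Gamma$ acts on $\cX_K$. They fix $o$, so they reverse no edge. Each stabilizer thus preserves a smooth curve through its point. Being tame, it acts faithfully and diagonalizably on the cotangent plane. Part (a) is read off from the local rings of Step 1.

For (b) and (c), choose a basis $(w',w)$ of $\Lambda\subset O_D^2$ with $w\in\Lambda'$, and put $X=[w']$ and $Y=[w]$. Let $\nu$ be a valuation of rational rank two on the edge. The stabilizer of the edge multiplies the initial forms of $X$ and $Y$ by $\chi'^{\,p}$ and $\chi^p$. So the character of a local coordinate downstairs is determined by its valuation. In case (b), Step 7 shows that the value group downstairs is generated by $p^i\nu(X)$ and $p^i\nu(Y)$ for some $i$. The coordinates at the $j$-th double point have the valuations of the $p^i$-th powers of $X^{j+1}/Y$ and $Y/X^j$. This gives (b).

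In case (c), let $(z,t)$ be local coordinates, with $z$ an equation of $E_\xi$. Near $\xi$, the valuations on the edge are monomial in $(z,t)$. The function $\nu(t)$ vanishes at $\xi$, so it is proportional to $\nu(Y/X)$. Up to a unit, a power of $z$ equals $F$ if the edge is in $\cT_0$, and $\pi$ otherwise. So $\nu(z)$ is proportional to $\nu(X)$. The value group has index $|G|/n$ in the one upstairs, as in Step 3. Hence $\nu(z)=p^i\nu(X)$ and $\nu(t)=p^{i'}\nu(Y/X)$ for some integers $i,i'$.

Compare this with an edge of $\cS$ oriented from $\xi$. There, by Step 7, the value group is generated by $p^{i+1}\nu(X)$ and $p^i\nu(Y)$. The exponent $i$ is the same, as one sees by evaluating at $\xi$. Upstairs, $\nu(X)$ and $\nu(Y)$ generate a subgroup of index $p^{\ell(\Lambda)}$ on both edges. Comparing indices gives $p^{i+i'}=p^{2i+1}/n$, which is (c).

Any other point is a smooth point of an exceptional line. If the line belongs to a chain, the stabilizer fixes three of its points. If it is some $E_\xi$, the point does not come from $\PP^1(\F_q)$. An element of its stabilizer lifts to a pair $(g,\gamma)$ of order prime to $p$ fixing a point above it. That order divides $q-1$, so the pair is diagonalizable over $\F_q$, and again it fixes three points. In both cases the stabilizer fixes the line pointwise.

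The quotient of a two-dimensional regular local ring by a tame diagonalizable group is the toric singularity attached to the monoid of invariant monomials. It is resolved by the corresponding Hirzebruch--Jung chain; see \cite[Section 10]{Kt} and \cite[Section 2]{CES}.
\end{proof}

\begin{rema}
\label{good}
If $p\ge5$ and $H_p$ contains both $1+p\Z_p$ and $\SL_2(\Z_p)$, then it contains all matrices with determinant in $1+p\Z_p$. So $X_H$ is a tame quotient of the smooth curve $X(M)_O$, with characters as in (a) for $\alpha=0$. The maximal order gives $X(M)$ itself.
\end{rema}

\begin{rema}
The intersection matrices of these models are explicit. As in \cite{EP}, the component group of the Jacobian is then found, for any given $H$, from a Smith normal form \cite[Section 9.6]{BLR}. We do not give a closed formula for it.
\end{rema}

\subsection{Examples}

In these examples $H=H_p\times\Gamma(M)$, and multiplicities are taken over $W$.

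\subsubsection{The group $R^\times$}

Here $\Gamma=\F_p^\times$ and $\chi=\chi'$. On an edge of $\cS$, the invariant monomials are generated by $Y/X$ and $X^p/Y$, which are dual to the two ends. So each chain contracts to a regular point of the quotient. The points of type (a) and (c) give no singularity. We obtain a regular model whose exceptional tree is {\em exactly} $\cS$, with multiplicities $m(\xi)$. Its Igusa parts are copies of $X(M)_k$ with multiplicities $(p-1)p^{\beta(B)-1}$. White curves have self-intersection $-p(p+1)$. Black curves have self-intersection $-1$, $-2$ or $-(p+1)$, according to their valence.

For $R=\Z_p+p^nM_2(\Z_p)$, that is, for full level $p^n$ modulo scalars, $\Delta=3n$ and $\cS$ is the ball of radius $n$ about $o$. As a check, take $p=n=2$. The minimal resolution is then a $(-3)$-curve met by five $(-2)$-curves. This is also the graph found by Katsura \cite{Ka} for the quotient by $\pm1$ of the square of a supersingular elliptic curve in characteristic $2$.

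\subsubsection{Prime level}

Let $H_p$ be the inverse image of a subgroup of $\GL_2(\F_p)$ of order prime to $p$ which contains the scalars, and let $\overline H$ be its image in $\mathrm{PGL}_2(\F_p)$. Then $\cS$ is the star of $o$. After contracting the leaves and their chains, the characters on $E_o$ are $\chi'$ and $\chi/\chi'$. In the regular model of the quotient, $E_o$ has multiplicity $p+1$, and it meets the following components:
\begin{itemize}
\item for each $\overline H$-orbit in $\PP^1(\F_p)$ with stabilizer of order $j$, an Igusa part of multiplicity $(p-1)/j$;
\item for each $\overline H$-orbit in $\PP^1(\F_q)\setminus\PP^1(\F_p)$ with stabilizer of order $j>1$, a line of multiplicity $(p+1)/j$ and self-intersection $-j$.
\end{itemize}
For Cartan subgroups and their normalizers, these are the four fine models of \cite{EP}. The same statement covers $\overline H=\mathfrak A_4$, $\mathfrak S_4$ and $\mathfrak A_5$.

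\subsubsection{Non-split Cartan subgroups of level $p^n$}

Let $L\subset M_2(\Q_p)$ be unramified, with $O_L\subset M_2(\Z_p)$, and let $R_0=O_L+p^nM_2(\Z_p)$. Then $\Delta=2n+1$ and $\Gamma=\F_q^\times$. The rays from $o$ to the $L$-stable ends start in two directions, and they split into $q$ directions at each odd distance. By Lemma~\ref{tree}(c), $\cS$ consists of these rays up to distance $2n-1$, together with the other neighbours of their white vertices. Contract the latter leaves and their chains.

At a white vertex $\chi=\chi'^{\,p}$ along the rays, so the invariant monomials are generated by $X^p/Y$ and $Y^p/X$. In the quotient, each white curve other than $E_o$ therefore contracts with its two chains to a regular point, and the two chains at $E_o$ contract as well. There remain one Igusa part of multiplicity $(p-1)p^{n-1}$ and, at each supersingular point, a line of multiplicity $(p+1)p^{n-1}$ crossing it. That line carries two lines of multiplicity $p^{n-1}$, and each line of multiplicity $p^j>1$ carries $p^2$ lines of multiplicity $p^{j-1}$. So there are $2p^{2n-2}$ reduced lines per supersingular point, in agreement with the count of components in \cite{LSV}.

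{\footnotesize
\begin{thebibliography}{99}

\bibitem{BN} {\it M. Baker, J. Nicaise}, Weight functions on Berkovich curves, Algebra Number Theory {\bf 10} (2016), 2053--2079.

\bibitem{BLR} {\it S. Bosch, W. L\"utkebohmert, M. Raynaud}, N\'eron models, Springer, 1990.

\bibitem{CES} {\it B. Conrad, B. Edixhoven, W. Stein}, $J_1(p)$ has connected fibers, Doc. Math. {\bf 8} (2003).

\bibitem{Ed} {\it B. Edixhoven}, Minimal resolution and stable reduction of $X_0(N)$, Ann. Inst. Fourier {\bf 40} (1990), 31--67.

\bibitem{EP} {\it B. Edixhoven, P. Parent}, Regular models of modular curves in prime level over $\Z_p^{\mathrm{ur}}$, Doc. Math. {\bf 29} (2024), 1017--1058.

\bibitem{Gr} {\it B. Gross}, On canonical and quasi-canonical liftings, Invent. Math. {\bf 84} (1986), 321--326.

\bibitem{Kt} {\it K. Kato}, Toric singularities, Amer. J. Math. {\bf 116} (1994), 1073--1099.

\bibitem{Ka} {\it T. Katsura}, On Kummer surfaces in characteristic $2$, Proceedings of the International Symposium on Algebraic Geometry (Kyoto, 1977), 525--542.

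\bibitem{KM} {\it N. Katz, B. Mazur}, Arithmetic moduli of elliptic curves, Annals of Math. Studies {\bf 108}, Princeton, 1985.

\bibitem{KR} {\it S. Kudla, M. Rapoport}, Height pairings on Shimura curves and $p$-adic uniformization, Invent. Math. {\bf 142} (2000), 153--223.

\bibitem{Ku} {\it F.-V. Kuhlmann}, Elimination of ramification I: the generalized stability theorem, Trans. Amer. Math. Soc. {\bf 362} (2010), 5697--5727.

\bibitem{Lo} {\it D. Lorenzini}, Arithmetical graphs, Math. Ann. {\bf 285} (1989), 481--501.

\bibitem{LSV} {\it J. Love, \'E. Studnia, J. Vonk}, Arithmetic intersections on non-split Cartan modular curves, preprint, arXiv:2604.06963.

\bibitem{OM} {\it O. T. O'Meara}, Introduction to quadratic forms, Springer, 1963.

\bibitem{Pi} {\it R. Pink}, Classification of pro-$p$ subgroups of $\SL_2$ over a $p$-adic ring, $p$ an odd prime, Compositio Math. {\bf 88} (1993), 251--264.

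\bibitem{Se68} {\it J.-P. Serre}, Abelian $l$-adic representations and elliptic curves, Benjamin, 1968.

\bibitem{Se72} {\it J.-P. Serre}, Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques, Invent. Math. {\bf 15} (1972), 259--331.

\bibitem{Vo} {\it J. Voight}, Quaternion algebras, Graduate Texts in Math. {\bf 288}, Springer, 2021.

\bibitem{We} {\it J. Weinstein}, Semistable models for modular curves of arbitrary level, Invent. Math. {\bf 205} (2016), 459--526.

\end{thebibliography}
}
\end{document}
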